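# Exact large-deviation asymptotics for subgraph counts in dense random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the probability that a subgraph count of $G(n,p)$ deviates from its mean by a constant factor. The formula holds for every fixed graph other than a matching, for both tails, and throughout the interior of the replica-symmetric phase. For triangles we give it in closed form and obtain point probabilities as well. As an application, we disprove a conjecture of Bianchi, Collet and Magnanini on phase coexistence in the edge–triangle model.

## 1. Introduction

Fix a graph $H$ with $\ell$ edges, no isolated vertices, and at least one pair of adjacent edges. Let $X$ be the fraction of the copies of $H$ in $K_n$ that are present in $G(n,p)$, so that $\mathbb E_pX=p^\ell$. Put
$$N=\binom n2,\qquad I_p(u)=u\log\frac up+(1-u)\log\frac{1-u}{1-p}.$$
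For a graphon $W$, let $I_p(W)=\iint I_p(W(x,y))\,dx\,dy$, and let $t(H,W)$ be the homomorphism density. Let $\mathcal T_r$ be the event $\{X\ge r^\ell\}$ if $r>p$, and $\{X\le r^\ell\}$ if $r<p$.

A pair $(p,r)\in(0,1)^2$ is *replica symmetric* if
$$I_p(W)\ge I_p(r)\quad\text{whenever}\quad (r-p)\big(t(H,W)-r^\ell\big)\ge0 .$$
Let $\Omega_H$ be the interior of the set of such pairs.

For sums of independent variables, the theorem of Bahadur and Rao [1] gives large-deviation probabilities up to a factor $1+o(1)$. We prove its analogue for subgraph counts.

### Previous results

**Fixed $r\ne p$.** Chatterjee and Varadhan [5] determined $\log\mathbb P_p(\mathcal T_r)$ up to $o(n^2)$. In the replica-symmetric phase it is $-NI_p(r)+o(n^2)$. For triangles in part of this phase, Chatterjee and Dey [3] obtained an error $O(n^{3/2})$.

Lubetzky and Zhao [15] showed that, for $d$-regular $H$ and $r>p$, replica symmetry holds exactly when $(r^d,I_p(r))$ lies on the convex minorant of $x\mapsto I_p(x^{1/d})$. For triangles this means
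$$p\ge \big[1+(1/r-1)^{1/(1-2r)}\big]^{-1}.\tag{1.1}$$
If $H$ satisfies Sidorenko's inequality, every pair with $r<p$ is replica symmetric, by Jensen's inequality.

**The range $r\to p$.** Féray, Méliot and Nikeghbali [8] obtained a $1+o(1)$ formula for $n^{-1}\ll|r-p|\ll n^{-1/2}$. Liu, Liu and Lu [13] treated this range for exponential random graphs. For larger $r-p=o(1)$, Goldschmidt, Griffiths and Scott [10] determined the logarithm of the upper tail up to $o(n(r-p)^2)+O(\log n)$.

**Point probabilities.** Gilmer and Kopparty [9] proved a local central limit theorem for triangles. Lintott, Perkins and Yap [12] obtained local large deviations for triangles in sparse random graphs.

To our knowledge, no $1+o(1)$ formula was known for triangles at any fixed $r\neq p$ in $(0,1)$.

### New results

Let $H_\wedge$ and $H_\triangle$ be the numbers of two-edge paths and triangles in $H$. Define
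$$\sigma=\sqrt{r(1-r)},\quad \lambda=\log\frac{r(1-p)}{p(1-r)},\quad a=\frac{\lambda\sigma^2H_\wedge}{\ell r},\quad b=\frac{3\lambda\sigma^3H_\triangle}{\ell r^2},$$
$$A=\frac{b^2}{12}-\frac{a+\log(1-a)}2.\tag{1.2}$$

**Theorem 1.** The set $\Omega_H$ is connected and contains the diagonal $r=p$, and $a<1$ on $\Omega_H$. There is a real-analytic function $B=B_H(p,r)$ on $\Omega_H$ such that
$$\mathbb P_p(\mathcal T_r)=(1+o(1))\,\frac{\exp\{-NI_p(r)+nA+B\}}{|\lambda|\,\sigma\sqrt{2\pi N}},$$
uniformly on compact subsets of $\Omega_H$ as $n|r-p|\to\infty$.

For general $H$, the proof expresses $B$ through a finite linear system and one integral. For triangles we evaluate it. Put
$$\gamma=\frac{1-2r}\sigma,\quad w=\frac a{1-a},\quad \chi=bw+\gamma\Big(aw+\frac{b^2}2\Big),\quad \omega=\frac{\sigma w}r+\frac{\sigma^2b}{3r^2},$$
$$Q=-\frac{w^2}2+\frac{\gamma^2w^3}{12}+\frac{\gamma bw^2}2+\frac{b^2w(w+\gamma^2)}4+\frac{\gamma^3b^3}{36}+\frac{b^4}{24}.$$

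**Theorem 2.** For $H=K_3$,
$$B=A+\log(1-a)+Q-\frac{\chi\omega}2-\frac{(1-2a)\omega^2}4.\tag{1.3}$$
Moreover, uniformly over $(p,r)$ in compact subsets of $\Omega_{K_3}$ such that $k=r^3\binom n3$ is an integer,
$$\mathbb P_p(\text{exactly }k\text{ triangles})=(1+o(1))\,\frac{\exp\{-NI_p(r)+nA+B\}}{nr^2\sigma\sqrt{2\pi N}}.$$

At $p=1/2$, condition (1.1) is strict for all $r$. Multiplying by $2^N$ therefore gives an asymptotic formula for the number of labelled graphs with exactly $k$ triangles, whenever $\frac18\le k/\binom n3\le 1-\epsilon$.

Our application concerns the edge–triangle model, whose weights are $\exp\{\frac\alpha n\#\text{triangles}+h\,\#\text{edges}\}$. On its first-order transition curve, the variational problem has two optimal densities $u_1<u_2$ [17]. Bianchi, Collet and Magnanini [2, Conjecture 3.3] conjectured that both occur with positive limiting probability. Their separate conjecture about the critical endpoint was recently disproved in [14].

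**Corollary 3.** At every point of the transition curve, excluding its endpoint, the edge density converges in probability to $u_1$. The phase $u_2$ has probability $e^{-\Theta(n)}$.

We make no claim about the symmetry-broken phase or the boundary of $\Omega_H$.

### Method

The key idea comes from Liu, Liu and Lu [13], who credit Fang and Liu for repeated Stein equations. One applies a conditional Stein identity under a tilted Gibbs measure, keeps the remainder inside the expectation, and applies the identity a second time. We do this for characteristic functions. One application gives a bound that is not integrable in the frequency. The second gives an integrable bound, and hence a local limit theorem.

To construct and normalize the tilt, we use three further ideas:

- a quadratic penalty, as in the Gaussian ensemble [7];
- spectral covering, as in Cook and Dembo [6];
- a hierarchy of moment equations, analogous to the loop equations of random matrix theory.

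For ferromagnetic exponential random graphs, expression (1.2) also appears in the finite-size drift correction of Miao and Zhao [16].

Throughout, $c,C>0$ are constants independent of $n$.

## 2. A Laplace expansion

Let $y_s$ be the edge indicators and $x_s=(y_s-r)/\sigma$, so that $x_s^2=1+\gamma x_s$. For a set $F$ of pairs, write $x_F=\prod_{s\in F}x_s$. Graphs $F$ have no isolated vertices, and $v(F),e(F)$ count their vertices and edges. Let $T_F$ be the average of $x_{F'}$ over the copies $F'$ of $F$ in $K_n$, and let $T_F(W)=t(F,(W-r)/\sigma)$.

Put $\varepsilon=1/(n-2)$. Consider a finite sum over nonempty graphs,
$$U=N\sum_Fc_F(\varepsilon)T_F,\qquad Z=\mathbb E_re^U,\qquad d\mu=Z^{-1}e^U\,d\mathbb P_r .$$
The $c_F$ are analytic near $\varepsilon=0$. They and $r$ may also depend analytically on parameters in a compact set, and all estimates are uniform in those parameters. Assume that $c_{K_2}(0)=0$ and that, for a fixed $\delta\in(0,1)$,
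$$f(W):=\sum_Fc_F(0)T_F(W)\le(1-\delta)I_r(W)\quad\text{for all graphons }W.\tag{2.1}$$
In this section, $a=c_\wedge(0)$ and $b=3c_\triangle(0)$, and $A,w$ are defined from them as above.

**Proposition 4.** We have $a\le1-\delta$. Each moment $m(F)=\mathbb E_\mu x_F$ has an asymptotic expansion to all orders in integer powers of $\varepsilon$, with coefficients analytic in the parameters. Moreover,
$$\log Z=nA+B_0+O(1/n),$$
where $B_0$ is analytic in the parameters.

*Proof.* **Step 1: the operator norm.** View $x$ as a symmetric matrix with zero diagonal. Let $\|x\|$ be its operator norm divided by $n$.

Consider an average of $x_F$ over embeddings with some vertices pinned. If $F$ has an edge with two unpinned ends, the average is $O(\|x'\|)$, where $x'$ is $x$ with the pinned rows and columns deleted. Indeed, after fixing all other vertices, the sum over those two ends is a bilinear form in bounded vectors. Telescoping gives in the same way
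$$|U(y)-U(\tilde y)|\le CN\|x-\tilde x\|\qquad(y,\tilde y\in[0,1]^N).$$

The matrix $x$ has $O(\sqrt n)$ eigenvalues of modulus above $n^{3/4}$. Round these eigenvalues and their eigenvectors to precision $n^{-3}$. This covers $[0,1]^N$ by $\exp(Cn^{3/2}\log n)$ convex sets of $\|\cdot\|$-diameter $O(n^{-1/4})$.

For such a set $\mathcal C$ of positive probability, let $\bar y=\mathbb E_r[y\mid\mathcal C]\in\mathcal C$. Superadditivity of relative entropy gives $-\log\mathbb P_r(\mathcal C)\ge\sum_sI_r(\bar y_s)$. Apply (2.1) to the step graphon of $\bar y$, with value $r$ on the diagonal blocks. This gives $U\le(1-\delta)\sum_sI_r(\bar y_s)+Cn^{7/4}$ on $\mathcal C$. Hence
$$\mathbb E_re^{U/(1-\delta)}\le e^{Cn^{7/4}}.$$

Jensen's inequality gives $Z\ge1$. Hölder's inequality then gives $\mu(\mathcal E)\le e^{Cn^{7/4}}\mathbb P_r(\mathcal E)^\delta$ for every event $\mathcal E$. By Hoeffding's inequality and a net of the sphere, $\mathbb P_r(\|x\|>n^{-1/9})\le e^{-cn^{16/9}}$. Since $16/9>7/4$, a bound of the same form holds under $\mu$.

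**Step 2: degrees and codegrees.** Put
$$g(u)=\tfrac12\sum_{k\ge2}c_{K_{1,k}}(0)\big((u-r)/\sigma\big)^k.$$
Apply (2.1) to the graphon equal to $u$ when exactly one coordinate is in $[0,\kappa]$, and to $r$ otherwise. Letting $\kappa\to0$ gives $g\le(1-\delta)I_r$. Expanding this at $r$, and expanding (2.1) for constant graphons, gives
$$a\le1-\delta,\qquad 2a+2c_{2K_2}(0)\le1-\delta.\tag{2.2}$$

Condition on the graph outside a vertex $i$, and suppose its matrix satisfies $\|x'\|\le n^{-1/9}$. Let $u_i=\deg(i)/(n-1)$. By Step 1, the terms of $U$ involving $i$ sum to $(n-1)g(u_i)+O(n^{8/9})$. Their conditional mean under $\mathbb P_r$ is zero. Also $\mathbb E_re^{(n-1)I_r(u_i)}\le n$.

Jensen's and Hölder's inequalities therefore give
$$\mu(\mathcal E\mid x')\le e^{Cn^{8/9}}\mathbb P_r(\mathcal E\mid x')^\delta .$$
Put $c_0=1/20$. By Hoeffding's inequality and a union bound, the event
$$\mathcal G=\Big\{\|x\|\le n^{-1/9},\ \ \Big|\sum_kx_{ik}\Big|\le n^{1-c_0},\ \ \Big|\sum_kx_{ik}x_{jk}\Big|\le n^{1-c_0}\ \ \forall i\ne j\Big\}$$
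satisfies $\mu(\mathcal G^c)=O(n^{-M})$ for every $M$.

We have
$$L_s:=\frac{\partial U}{\partial x_s}=\sum_Fc_F(\varepsilon)\sum_{s'\in E(F)}T_{F,s'}(s),\tag{2.3}$$
where $T_{F,s'}(s)$ averages $x_{F-s'}$ over the embeddings sending $s'$ to $s$. If $F\ne K_2$, either $F$ has an edge disjoint from $s'$, or summing over one unpinned vertex produces a degree or codegree sum. Thus, on $\mathcal G$,
$$T_{F,s'}(s)=O(n^{-c_0})\quad(F\ne K_2),\qquad L_s=O(n^{-c_0}).\tag{2.4}$$

**Step 3: a crude moment bound.** Fix a copy of $F$, condition on all other edges, and write $U=\sum_{S\subseteq F}J_Sx_S$. For nonempty $S$ we have $J_S=O(n^{2-v(S)})$, and $J_{\{s\}}=L_s+O(1/n)$. If the conditioning is compatible with $\mathcal G$, it follows that $J_S=O(n^{-c_0v(S)/2})$.

Expand $\prod_{S\neq\emptyset}\big(1+(e^{J_Sx_S}-1)\big)$. A term is orthogonal to $x_F$ under $\mathbb P_r$ unless its sets $S$ cover $F$. Hence
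$$m(F)=O(n^{-c_0v(F)/2}).\tag{2.5}$$

**Step 4: moment equations.** Choose an edge $s$ of $F$. Conditioning on the other edges gives
$$m(F)=\mathbb E_\mu[x_{F-s}\,\tau(L_s)],\qquad \tau(z)=\frac{d}{dz}\log\mathbb E_re^{zx_s}=z+\frac\gamma2z^2+\frac{\gamma^2-2}6z^3+\cdots.\tag{2.6}$$
Replace $\tau$ by its Taylor polynomial of large degree $d$. By (2.4), the error is $O(n^{-c_0d})$.

By (2.3), each term of $L_s^j$ places the unpinned vertices of $j$ graphs at random. Classify placements by their coincidences with one another and with $V(F)$. Call a vertex outside $V(F)$ *new*. Define the *cost* of a term to be
$$\#\{\text{unpinned vertices}\}-\#\{\text{distinct new vertices used}\}+\#\{\text{factors coming from }K_2\}.$$
A term of cost $k$ has a coefficient that is analytic in $\varepsilon$ and is $O(\varepsilon^k)$. Reducing by $x^2=1+\gamma x$, we obtain
$$m(F)=\sum_{F'}M_{F,F'}(\varepsilon)\,m(F')+O(n^{-c_0d}),\qquad m(\emptyset)=1.\tag{2.7}$$

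A term of cost $k\ge1$ can remove only the ends of $s$ and at most $k$ other vertices of $F$. So it has $v(F')\ge v(F)-3k$.

A term of cost zero replaces $s$ by at least one edge avoiding $V(F)\setminus s$. So it has $v(F')\ge v(F)$ and $e(F')\ge e(F)$. Equality in both forces $j=1$, a factor coming from $\wedge$ or $2K_2$, and $F'\cong F$.

Thus $M(0)$ is triangular when graphs are ordered by $v+e$. Its diagonal entry is $0$, $a$ or $2a+2c_{2K_2}(0)$, according as $s$ has zero, one or two ends of degree one. By (2.2), these entries are at most $1-\delta$.

Restrict (2.7) to graphs with at most $d$ vertices. By (2.5), this adds an error $O(n^{-c_0d/2})$. The finite system without its error terms is invertible for small $\varepsilon$. Its solution $\hat m$ is analytic in $\varepsilon$ and the parameters, and $m-\hat m=O(n^{-c_0d/2})$. Since $d$ is arbitrary, the expansions exist.

**Step 5: leading terms.** Rescale $\hat m(F)$ by $\varepsilon^{-v(F)/3}$. The rescaled entries $\varepsilon^{(v(F')-v(F))/3}M_{F,F'}$ converge as $\varepsilon\to0$, and those with $v(F')>v(F)$ tend to zero. The limiting system is block triangular with invertible diagonal blocks, so the rescaled solution is bounded. Therefore
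$$m(F)=O(\varepsilon^{\lceil v(F)/3\rceil}).\tag{2.8}$$

Take $F=\wedge$ or $\triangle$ on $\{1,2,3\}$, with $s=12$. Modulo $\varepsilon^2$, only two kinds of term survive: cost zero with $v(F')=3$, and cost one with $F'=\emptyset$. The latter contribute $\varepsilon\,\mathbb E_r[x_{F-s}z_3]$, where
$$z_k=a(x_{1k}+x_{2k})+bx_{1k}x_{2k}.$$
We get $m(\wedge)=a\,m(\wedge)+a\varepsilon+O(\varepsilon^2)$, and so
$$m(\wedge)=w\varepsilon+O(\varepsilon^2),\qquad m(\triangle)=b\varepsilon+O(\varepsilon^2).\tag{2.9}$$

Finally, $tU$ satisfies the hypotheses uniformly for $t\in[0,1]$. Writing $m_t$ for its moments,
$$\log Z=N\int_0^1\sum_Fc_F(\varepsilon)m_t(F)\,dt=\frac n2\int_0^1\Big(\frac{ta^2}{1-ta}+\frac{tb^2}3\Big)dt+B_0+O(1/n),$$
with $B_0$ analytic. The first term equals $nA$. ∎

## 3. The tilt

Fix $p$, and put $\theta=r^\ell$ and $\Phi(\theta)=I_p(\theta^{1/\ell})$. Then $\Phi'(\theta)=\lambda/(\ell r^{\ell-1})$. We use
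$$I_p(W)=I_p(r)+\lambda\!\int\!(W-r)+I_r(W),\qquad 2(u-r)^2\le I_r(u)\le\frac{(u-r)^2}{\sigma^2}.\tag{3.1}$$
For $K\ge0$, define
$$f(W)=\Phi'(\theta)\big(t(H,W)-\theta\big)-\lambda\!\int\!(W-r)-\frac K2\big(t(H,W)-\theta\big)^2 .$$

**Lemma 5.** The set $\Omega_H$ is connected and contains the diagonal. Every point of $\Omega_H$ has a compact neighbourhood on which, for some fixed $K$ and $\delta$, condition (2.1) holds and $D:=\Phi''(\theta)+K>0$. At points of the diagonal one may take $K=0$.

*Proof.* For $K=0$, the function $f$ is $\lambda$ times a combination of terms $T_F(W)$ with $e(F)\ge2$. Each is $O(\|W-r\|_2^2)$ by Cauchy–Schwarz, so $|f|\le C|\lambda|I_r$. Together with (3.1), this proves the claims about the diagonal.

By (3.1), replica symmetry says that $I_r(W)+\lambda\int(W-r)\ge0$ whenever $t(H,W)$ is on the tail side of $\theta$. This is preserved when $\lambda$ is multiplied by a number in $(0,1]$. Hence $\Omega_H$ is connected.

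Near an off-diagonal point of $\Omega_H$, replica symmetry also survives multiplication of $\lambda$ by $1/(1-\kappa)$, for some fixed $\kappa>0$. Consequently,
$$I_p(W)\ge I_p(r)+\kappa I_r(W)\quad\text{whenever}\quad\lambda\big(t(H,W)-\theta\big)\ge0.\tag{3.2}$$
Given any $W$, write $t(H,W)=\theta_1=r_1^\ell$. Then
$$I_r(W)-f(W)=I_p(W)-\Phi(\theta)-\Phi'(\theta)(\theta_1-\theta)+\frac K2(\theta_1-\theta)^2.$$
If $r_1$ is close to $r$, then (3.2) at $(p,r_1)$ gives
$$I_p(W)\ge\Phi(\theta_1)+\kappa\|W-r\|_2^2-2\kappa(r-r_1)^2 .$$
By Taylor's theorem, $I_r(W)-f(W)\ge\kappa\|W-r\|_2^2$ for large $K$. If $r_1$ is not close to $r$, the penalty alone gives this bound for large $K$. Now (3.1) yields (2.1), and increasing $K$ ensures $D>0$. ∎

To prove uniform statements, it suffices to treat a sequence $(p_n,r_n)$ converging to a point of $\Omega_H$. We fix such a sequence and suppress the index. Take $K$ from Lemma 5, with $K=0$ if the limit is on the diagonal. Set
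$$Y=\frac{N(X-\theta)}{\ell r^{\ell-1}},\qquad U=\lambda Y-\lambda\sum_s(y_s-r)-\frac{K'Y^2}N,\qquad K'=\frac K2\ell^2r^{2\ell-2}.$$
Substituting $y=r+\sigma x$ gives
$$Y=\frac{Nr}\ell\sum_{\emptyset\ne F\subseteq E(H)}(\sigma/r)^{e(F)}T_F.\tag{3.3}$$

A product $T_FT_{F'}$ equals $T_{F\sqcup F'}$ plus a combination of terms $T_{F''}$ with analytic $O(\varepsilon)$ coefficients. Its constant term is $O(\varepsilon^2)$. So $U$ has the form in Section 2, apart from an additive constant analytic in $\varepsilon$, which we absorb into $B_0$.

At $\varepsilon=0$, the penalty involves only disconnected graphs. Hence $a$ and $b$ have the values given in Section 1, and Proposition 4 shows that $a<1$. For every event $\mathcal E$,
$$\mathbb P_p(\mathcal E)=e^{-NI_p(r)}Z\;\mathbb E_\mu\big[\mathbf 1_{\mathcal E}\,e^{-\lambda Y+K'Y^2/N}\big].\tag{3.4}$$

Let $A'=\partial_\theta A$, and define the analytic function
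$$B=B_0+\tfrac12\log\big(\sigma^2\ell^2r^{2\ell-2}D\big)-(A')^2/D.\tag{3.5}$$

**Lemma 6.** Under $\mu$, the variable $Y/\sqrt N$ converges to a nondegenerate normal law. Its density $\psi$ satisfies
$$Z\psi(0)\sim \frac{e^{nA+B}}{\sigma\sqrt{2\pi}}.$$

*Proof.* Let $\Psi(\theta)=\Phi(\theta)+K\theta^2/2$. The measure $\mu$ is proportional to $e^{N[\Psi'(\theta)X-KX^2/2]}\mathbb P_p$, with normalizing constant $e^{N[\theta\Psi'(\theta)-\Psi(\theta)]}Z(\theta)$.

For fixed real $z$, choose $\theta_1$ near $\theta$ with $\Psi'(\theta_1)=\Psi'(\theta)+z/\sqrt N$. By Proposition 4,
$$\begin{aligned}\log\mathbb E_\mu e^{z\sqrt N(X-\theta)}&=N\big[\Psi(\theta)-\Psi(\theta_1)-\Psi'(\theta_1)(\theta-\theta_1)\big]+\log\frac{Z(\theta_1)}{Z(\theta)}\\&=\frac{z^2}{2D}+\frac{\sqrt2A'z}D+o(1).\end{aligned}$$
This proves convergence, with $\psi(0)=\lim\ell r^{\ell-1}\sqrt{D/2\pi}\,e^{-(A')^2/D}$. Now use (3.5). ∎

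## 4. Two applications of the Stein identity

### Conditional estimates

Let $\Delta_sF=F|_{y_s=1}-F|_{y_s=0}$, and let $F^s$ be $F$ evaluated after flipping $y_s$. The product rule is $\Delta_s(FG)=F\Delta_sG+G^s\Delta_sF$. Put
$$q_s=\mu(y_s=1\mid\text{other edges}),\qquad \zeta_s=y_s-q_s,\qquad v_s=q_s(1-q_s).$$

A mixed difference of $U$ or $Y$, in distinct pairs spanning $j$ vertices, is $O(n^{2-j})$. Set $\Gamma_{st}=n^{2-|s\cup t|}$ for $s\ne t$, and $\Gamma_{ss}=0$. Then $c\le q_s\le1-c$ and $|\Delta_tq_s|\le C\Gamma_{st}$. Direct counting gives
$$\sum_s\Gamma_{st}\le3,\qquad\sum_s\Gamma_{st}^2\le\frac3n,\qquad\sum_{s\ne t,u}\big(\Gamma_{st}\Gamma_{su}+n^{2-|s\cup t\cup u|}\big)\le C\Gamma_{tu}\quad(t\ne u).\tag{4.1}$$

Fix a small $\rho>0$. Let $\mathcal B$ be any set of pairs among the first $\lfloor\rho n\rfloor$ vertices, and condition on all edges outside $\mathcal B$. In this section, $\mathbb E$ and $\operatorname{Var}$ refer to this conditional law, and sums run over $\mathcal B$. The conditional Stein identity is
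$$\mathbb E[\zeta_sF]=\mathbb E[v_s\Delta_sF].\tag{4.2}$$

For small $\rho$, we have $\sum_s\|\Delta_tq_s\|_\infty\le C\rho\le\frac12$. Glauber dynamics on $\mathcal B$ then contracts Hamming distance by the factor $1-1/(2|\mathcal B|)$. By [11, Theorem 13.1], its spectral gap is at least $1/(2|\mathcal B|)$. Thus
$$\operatorname{Var}F\le C\sum_s\mathbb E|\Delta_sF|^2.\tag{4.3}$$

If each $g_s$ is a function not depending on $y_s$, then
$$\mathbb E\Big|\sum_s\zeta_sg_s\Big|^2\le C\sum_s\mathbb E|g_s|^2+C\sum_{s,t}\mathbb E|\Delta_tg_s|^2.\tag{4.4}$$
To see this, take the $g_s$ real. For $s\ne t$, identity (4.2) gives
$$\mathbb E[\zeta_sg_s\zeta_tg_t]=\mathbb E[v_t(\Delta_sg_t)\Delta_t(v_sg_s)]-\mathbb E[v_sg_sg_t^s\Delta_sq_t].$$
The right side has modulus at most
$$C\,\mathbb E\big[|\Delta_sg_t||\Delta_tg_s|+\Gamma_{st}|g_s|(|g_t|+|\Delta_sg_t|)\big].$$
Summing and using (4.1) proves (4.4).

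Finally, (4.2), (4.4) and Cauchy–Schwarz give, for nonempty $\mathcal S\subseteq\mathcal B$ and real $F$,
$$\operatorname{Var}F\ge\frac c{|\mathcal S|}\Big(\sum_{t\in\mathcal S}\mathbb E[v_t\Delta_tF]\Big)^2.\tag{4.5}$$

### The characteristic function

**Lemma 7.** For every fixed $M\geq1$, with $C$ independent of $M$,
$$n\int_{M/n\le|\xi|\le\log n}|\mathbb E_\mu e^{i\xi Y}|\,d\xi\le\frac CM+o(1).$$

*Proof.* Let $\mathcal B$ contain all pairs among the first $\lfloor\rho n\rfloor$ vertices. By Markov's inequality, we may restrict to conditionings under which $\mathcal G^c$ has probability at most $n^{-10}$. The others have superpolynomially small total probability.

**The identity.** By (4.2), the operator $\mathcal LF=\sum_s\zeta_s\Delta_sF$ satisfies $\mathbb E[F\mathcal LG]=\mathbb E[G\mathcal LF]$. Put $\varphi_s=\xi\Delta_sY$. Checking the two values of $y_s$ gives $\mathcal Le^{i\xi Y}=\Lambda e^{i\xi Y}$, where
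$$\Lambda=\sum_s(\alpha_s+\zeta_s\beta_s),\qquad\alpha_s=2v_s(1-\cos\varphi_s),\qquad\beta_s=(1-2q_s)(1-\cos\varphi_s)+i\sin\varphi_s.$$
Let $V=\mathbb E\Lambda$ and $R=\Lambda-V$. With $d_s=\operatorname{dist}(\varphi_s,2\pi\mathbb Z)$, we have $V\asymp\sum_s\mathbb Ed_s^2$.

The first application of the identity is $\mathbb E\mathcal Le^{i\xi Y}=0$, which gives
$$V\,\mathbb Ee^{i\xi Y}=-\mathbb E[Re^{i\xi Y}].$$
Keep $R$ inside the expectation and apply the identity again: $\mathbb E[R\Lambda e^{i\xi Y}]=\mathbb E[e^{i\xi Y}\mathcal LR]$. Combining the two,
$$V^2\,\mathbb Ee^{i\xi Y}=\mathbb E\big[(R^2-\mathcal LR)e^{i\xi Y}\big].\tag{4.6}$$

**A lower bound on $V$.** Let $s,t\in\mathcal B$ be adjacent. Up to a factor of order $n^{2-v(H)}$, the difference $\Delta_s\Delta_tY$ counts the copies of $H$ through $s,t$ whose other edges are present. Since $H$ has adjacent edges, at least $cn^{v(H)-3}$ candidate copies lie inside $\mathcal B$. Each has conditional probability at least $c$ of being counted.

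Hence $\mathbb E[v_t\Delta_t\Delta_sY]\ge c/n$. Applying (4.5) to the pairs adjacent to $s$ gives $\operatorname{Var}(\Delta_sY)\ge c/n$.

Let $2\pi k$ be the multiple of $2\pi$ nearest to $\xi$. On $\mathcal G$, equations (2.4) and (3.3) give $\Delta_sY=1+O(n^{-c_0})$, so $d_s\ge|\varphi_s-2\pi k|/3$. Everywhere, $|\varphi_s-2\pi k|\le C|\xi|$, so $\mathcal G^c$ contributes negligibly. Therefore
$$V\ge c\big[n\xi^2+n^2(\bar m\xi-2\pi k)^2\big],\tag{4.7}$$
where $\bar m=|\mathcal B|^{-1}\sum_s\mathbb E\Delta_sY=1+o(1)$ does not depend on $\xi$.

**The remainder.** Put $\Theta=1+|\xi|$. For fixed $y_s$, the $s$-th summand of $\Lambda$ is a smooth function of $(\Delta_sU,\Delta_sY)$. Its first and second derivatives are $O(\Theta|\xi|)$. By (4.1),
$$|\Delta_t\Delta_u\Lambda|\le C\Theta|\xi|\Gamma_{tu},\qquad\sum_{t,u}\mathbb E|\Delta_t\Delta_u\Lambda|^2\le C\Theta^2n\xi^2.$$
The product rule gives
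$$\Delta_t\Lambda=\beta_t+\sum_{s\ne t}\big(\zeta_s\Delta_t\beta_s-\beta_s^t\Delta_tq_s+\Delta_t\alpha_s\big).$$
The first term in parentheses has mean zero by (4.2). The other two are $O\big(\Theta\Gamma_{st}(d_s+|\xi|\Gamma_{st})\big)$. Also $|\beta_t|\le Cd_t$. So (4.1) yields
$$\sum_t|\mathbb E\Delta_t\Lambda|^2\le C\Theta^2(V+\xi^2).$$

Apply (4.3) to each $\Delta_t\Lambda$ and use (4.7). This gives $\sum_t\mathbb E|\Delta_t\Lambda|^2\le C\Theta^2V$. Then (4.3) and (4.4) give
$$\mathbb E|R|^2+\mathbb E|\mathcal LR|^2\le C\Theta^2V.$$
By (4.6), and the trivial bound when $V\le1$,
$$|\mathbb Ee^{i\xi Y}|\le\frac{C\Theta^2}{1+V}.$$

Integrate this bound using (4.7). The range with $k=0$ contributes at most $C/(Mn)$. Each of the $O(\log n)$ other ranges contributes $O(n^{-3/2}\log^2n)$. Averaging over the conditioning finishes the proof. ∎

## 5. Proof of Theorem 1

Let $g$ be continuous and integrable, with compactly supported Fourier transform. Fourier inversion and Lemmas 6 and 7 give, uniformly in $z$,
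$$\sqrt N\,\mathbb E_\mu g(Y-z)=\psi(z/\sqrt N)\int g+o(1).$$
The indicator of a bounded interval $J$ lies between two such functions whose integrals are arbitrarily close (Selberg's functions; see [18]). Hence, uniformly in $z$,
$$\sqrt N\,\mu(Y\in z+J)=|J|\,\psi(z/\sqrt N)+o(1).\tag{5.1}$$
We apply (3.4) to $\mathcal T_r=\{\lambda Y\ge0\}$.

Suppose first that the limit point is on the diagonal. Then $K'=0$, $\lambda\to0$ and $|\lambda|\sqrt N\to\infty$. Summing (5.1) over unit intervals shows that the expectation in (3.4) is asymptotic to
$$\frac{\psi(0)}{|\lambda|\sqrt N}.\tag{5.2}$$

Now suppose that the limit point is off the diagonal. Fix a small $\kappa'>0$. On $\mathcal T_r\cap\{|Y|\le\kappa'N\}$, the integrand in (3.4) is at most $e^{-|\lambda Y|/2}$, and it is $(1+o(1))e^{-\lambda Y}$ for bounded $Y$. By (5.1), Riemann sums and dominated convergence, this part of the expectation is again asymptotic to (5.2).

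For the remaining part, consider graphons with $t(H,W)$ on the tail side of $\theta$ and bounded away from it. They have $I_r(W)\ge c$, so (3.2) gives $I_p(W)\ge I_p(r)+c$. The large-deviation upper bound of [5] yields
$$\mathbb P_p(\mathcal T_r,\ |Y|>\kappa'N)\le e^{-NI_p(r)-cN}.$$
Here we used that replacing $p_n$ by its limit changes probabilities by a factor $e^{o(N)}$. This part is negligible.

In both cases, (3.4), (5.2) and Lemma 6 give the stated formula. That formula determines $B$ off the diagonal. So the local analytic definitions (3.5) agree on overlaps. ∎

## 6. Proof of Theorem 2

### Point probabilities

Here $Y=\Delta\,(\#\text{triangles}-k)$, where the lattice span is $\Delta=\varepsilon/r^2$. By (3.4) and Lemma 6, it suffices to prove $\mu(Y=0)\sim\Delta\psi(0)/\sqrt N$. By lattice Fourier inversion and Lemmas 6 and 7, this follows from
$$|\mathbb E_\mu e^{i\xi Y}|\le e^{-c\log^2n}\qquad(\log n\le|\xi|\le\pi/\Delta).\tag{6.1}$$

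As in [9], we condition on everything outside a matching. Among the first $\lfloor\rho n\rfloor$ vertices, choose a matching $\mathcal M$ and a disjoint vertex set $\mathcal R$, both of size at least $cn$. Let $P_s$ be the codegree of the pair $s$.

Given the edges outside $\mathcal M$, we have $Y=Y_0+S$, where $S=\Delta\sum_{s\in\mathcal M}P_sy_s=O(n)$. The conditional law is a product measure, with probabilities bounded away from $0$ and $1$, reweighted by $e^{-K'S^2/N}\ge c$.

Write $e^{-K'S^2/N}=\mathbb E_ge^{igS}$ with $g\sim\mathcal N(0,2K'/N)$, and put $\vartheta=\Delta(\xi+g)$. Then
$$|\mathbb E_\mu e^{i\xi Y}|\le C\,\mathbb E_g\mathbb E_\mu\prod_{s\in\mathcal M}F_s,\qquad F_s=e^{-c(1-\cos\vartheta P_s)}.$$
We may assume $|g|\le1$, at a cost of $e^{-cN}$. Then $c\log n/n\le|\vartheta|\le4$.

Fix $s\in\mathcal M$. Let $\mathcal B$ consist of the pairs joining the ends of $s$ to $j$ vertices of $\mathcal R$, and condition on all other edges. By (4.3) and (4.5), $\operatorname{Var}P_s\asymp j$. Applying (4.3) to $(P_s-\mathbb EP_s)^2$ bounds the fourth central moment by $Cj^2$. Hence
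$$1-|\mathbb Ee^{i\vartheta P_s}|^2\ge cj\vartheta^2-Cj^2\vartheta^4 .$$

Fix a small $c_1>0$. If $\vartheta^2\le c_1$, take $j=\min(|\mathcal R|,\lfloor c_1/\vartheta^2\rfloor)$. Otherwise take $j=1$, in which case $P_s$ takes two consecutive values, each with probability at least $c$. In both cases,
$$\mathbb EF_s\le1-c\min(1,n\vartheta^2).$$
The other factors $F_{s'}$ do not depend on the edges in $\mathcal B$. Removing the factors one at a time proves (6.1).

### The constant

Both sides of (1.3) are analytic on the connected set $\Omega_{K_3}$, so we may work near the diagonal. There $K=0$ and
$$U=N\big(aT_\wedge+\tfrac b3T_\triangle\big),\qquad L_{12}=\varepsilon\sum_{k\ge3}z_k.$$
Fix $r$ and regard $a,b$ as independent small parameters. Equation (2.6) for $F=K_2$, together with (2.8) and (2.9), gives
$$m(K_2)=\eta\varepsilon+O(\varepsilon^2),\qquad\eta=\frac{\chi}{1-2a}.$$

**A factorization rule.** We claim that the joint cumulant of $(x_s)_{s\in F}$ is $O(\varepsilon^{v(F)-2})$.

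This cumulant has a uniform expansion to all orders, with coefficients analytic in $(a,b)$. Each of its derivatives in $(a,b)$ is polynomially bounded in $n$. Difference quotients whose step is a large power of $\varepsilon$ therefore show that the expansion may be differentiated termwise.

At $a=b=0$, a $j$-th derivative is $\varepsilon^j$ times a sum of product-measure cumulants indexed by $j$ vertex triples. A term vanishes unless the triples cover $F$ and are connected through shared pairs. They then span at most $j+2$ vertices. So the derivative is $O(\varepsilon^jn^{j+2-v(F)})$. Thus all Taylor coefficients of the terms of order below $\varepsilon^{v(F)-2}$ vanish, which proves the claim.

Let $\langle F\rangle$ be the coefficient of $\varepsilon^2$ in $m(F)$. By the claim, (2.8) and the moment–cumulant formula, we have the following rule when $v(F)\ge5$. To compute $\langle F\rangle$, sum over the partitions of $E(F)$ into two parts, each an edge, a two-edge path or a triangle. Each partition contributes the product of the corresponding weights $\eta$, $w$, $b$.

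**Second-order equations.** Apply (2.6) with $s=12$ and $\phi=x_{F-s}$, for the graphs in the table below. Modulo $\varepsilon^3$:

- terms of cost two contribute only through $F'=\emptyset$;
- terms of cost one contribute only when $v(F')\le3$;
- terms of cost zero give triangle-free graphs, which contribute only when $e(F')\le4$.

These rules exclude $L_{12}^j$ for $j\ge4$. Indeed, a term of cost zero then has at least five edges, and one of cost one has at least four vertices. A term of cost two cannot cancel both $\phi$ and all new vertices.

The table lists the coefficient of $\varepsilon^2$ in $\mathbb E_\mu[\phi L_{12}^j]$. Subscripts give the cost, and $P_4$ is the three-edge path. **The last three rows are for $b=0$.**

| $F$; $\phi$ | $j=1$ | $j=2$ | $j=3$ |
|---|---|---|---|
| $C_4$; $x_{23}x_{34}x_{14}$ | $[2aw^2]_0+[2aw+2b^2]_1$ | $0$ | $0$ |
| $P_4$; $x_{13}x_{24}$ | $[2aw\eta+bw^2]_0+[2a\eta+2bw]_1$ | $[2a^2w^2]_0+[4a^2w]_1+[2a^2]_2$ | $0$ |
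| $\triangle$; $x_{13}x_{23}$ | $[2a\langle P_4\rangle+b\langle C_4\rangle]_0+[2(a+b\gamma)\eta+(2a+b\gamma)\gamma w]_1$ | $[4a^2w^2]_0+[6a^2w+3b^2w+4ab(\eta+\gamma w)]_1+[2a^2+4ab\gamma+b^2\gamma^2]_2$ | $[6a^2bw]_1+[6a^2b+3b^3]_2$ |
| $2K_2$; $x_{34}$ | $[2a\langle2K_2\rangle]_0+[4aw]_1$ | $[2a^2w\eta]_0+[2a^2\eta]_1$ | $0$ |
| $K_{1,3}$; $x_{13}x_{14}$ | $[a\langle K_{1,3}\rangle+aw\eta]_0+[2a(\eta+\gamma w)]_1$ | $[4a^2w^2]_0+[6a^2w]_1+[2a^2]_2$ | $0$ |
| $\wedge$; $x_{13}$ | $[a(\langle\wedge\rangle-w+\langle2K_2\rangle)]_0+[a(\gamma\eta+w)]_1$ | $[a^2(\langle K_{1,3}\rangle+3w\eta)]_0+[3a^2(2\eta+\gamma w)]_1+[a^2\gamma]_2$ | $[6a^3w^2]_0+[12a^3w]_1+[6a^3]_2$ |

By (2.6), $\langle F\rangle$ is the sum of its three entries with weights $1$, $\gamma/2$ and $(\gamma^2-2)/6$. Solve the rows in order, using $a(1+w)=w$ and $(1-2a)\eta=\chi$. This gives
$$\langle C_4\rangle=2w^2+2b^2,\qquad\langle P_4\rangle=2w\eta+2bw+(b+\gamma)w^2,$$
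$$\langle\triangle\rangle=3\eta(w+\gamma b)+3\gamma w^2+3bw(w+\gamma^2)+\tfrac12\gamma^3b^2+b^3.$$
For $b=0$, it gives
$$\langle2K_2\rangle=\eta^2+\frac{4w^2}{1-w},\qquad\langle K_{1,3}\rangle=3w\eta+\gamma w^2(3+w),$$
$$\langle\wedge\rangle=\eta^2+\gamma\eta w(2+w)+\tfrac12\gamma^2w^2(1+w)^2+\frac{2w^3(1+w)}{1-w}.$$

**Integration.** We have $\partial_a\log Z=Nm(\wedge)$ and $\partial_b\log Z=Nm(\triangle)/3$. Also $N\varepsilon=\frac{n+1}2+O(1/n)$ and $N\varepsilon^2=\frac12+O(1/n)$. Hence $B_0=A+\Xi$, where
$$\Xi(0,0)=0,\qquad\partial_a\Xi|_{b=0}=\tfrac12\langle\wedge\rangle,\qquad\partial_b\Xi=\tfrac16\langle\triangle\rangle.$$
Differentiation verifies that the solution is
$$\Xi=\log(1-a)-\tfrac12\log(1-2a)+\frac{\chi^2}{4(1-2a)}+Q.$$

Now return to $a=\lambda(1-r)$ and $b=\lambda\sigma^3/r^2$. Since $\partial_r\lambda=\sigma^{-2}$, we find
$$9r^4\sigma^2D=1-2a,\qquad2\sigma\,\partial_rA=\chi+(1-2a)\omega.$$
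So (3.5) becomes
$$B=A+\Xi+\tfrac12\log(1-2a)-\frac{(\chi+(1-2a)\omega)^2}{4(1-2a)},$$
which is (1.3). ∎

## 7. Proof of Corollary 3

Let $p=e^h/(1+e^h)$. The model is $\mathbb P_p$ reweighted by $\exp\{\frac\alpha3(N-n+1)X\}$.

On the transition curve, $\alpha>27/8$, and $\alpha u^3/3-I_p(u)$ has exactly two global maximizers $u_1<2/3<u_2$ [17]. Outside an event of probability $e^{-cn^2}$, the graph lies within any prescribed cut distance of one of these two constants [4].

At $r=u_i$, the first- and second-order conditions give $\lambda=\alpha r^2$ and $a=\alpha r^2(1-r)\le\frac12$. Global maximality gives
$$I_r(u)\ge\frac\alpha3(u-r)^2(u+2r)\ge\frac{2\lambda}{3r}(u-r)^2\qquad(0\le u\le1).$$
For triangles, the Lubetzky–Zhao criterion is equivalent to $I_r(u)\ge\frac\lambda{2r}(u-r)^2$ for all $u$. It holds here with a strict margin, so $(p,u_i)\in\Omega_{K_3}$.

Sum the point probabilities of Theorem 2 over $X$ in a small neighbourhood of $u_i^3$. The weight of phase $i$ is
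$$\exp\big\{N\big(\alpha u_i^3/3-I_p(u_i)\big)+nG(u_i)+o(n)\big\},$$
where, with $a(u)=\alpha u^2(1-u)$,
$$G(u)=-\frac{\alpha u^3}3+\frac{\alpha^2u^3(1-u)^3}{12}-\frac{a(u)+\log(1-a(u))}2.$$
The terms of order $N$ agree for the two phases. It remains to prove that $G(u_1)>G(u_2)$.

If $u_1\ge\frac12$, then $a(u_1)\le\frac12$ forces $\alpha\le4$. So $a(u)\le16/27$ everywhere, and on $[\frac12,1]$,
$$\frac{G'(u)}{\alpha u^2}=-1+\frac\alpha4(1-u)^2(1-2u)+\frac{\alpha u(1-u)(2-3u)}{2(1-a(u))}\le-1+\frac{27}{44}<0.$$

If $u_1<\frac12$, then $G(u_1)\ge-\alpha/24$. Since $u_2>2/3$ and $a(u_2)\le\frac12$,
$$G(u_2)\le-\frac{8\alpha}{81}+\frac1{96}+\frac12\Big(\log2-\frac12\Big)<-\frac{8\alpha}{81}+0.11.$$
Finally, $\alpha(\frac8{81}-\frac1{24})>\frac{37}{192}>0.11$. So $G(u_1)>G(u_2)$ in both cases. ∎
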